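\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition} \newtheorem{definition}[theorem]{Definition}}

\newcommand{\eps}{\epsilon}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\bx}{box}
\DeclareMathOperator{\hor}{hor}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\up}{up}
\DeclareMathOperator{\cre}{credit}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\spn}{sp}

\begin{document}

\title{A Polynomial Time Approximation Scheme for\\ Reordering Buffer Management}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
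In the reordering buffer management problem (RBM), $n$ colored items pass in a
given order through a buffer that holds $k$ items. Any item in the buffer may
be output next, and the goal is to minimize the number of color changes in the
output. The problem is NP-hard. Avigdor-Elgrabli and Rabani gave a constant
factor approximation algorithm, and Im and Moseley lowered the constant to
about $66$.

We give, for every fixed $\eps>0$, a deterministic polynomial time
$(1+\eps)$-approximation algorithm. It handles every buffer size and uses no
extra buffer space, and the exponent of its running time depends only on $\eps$.
Thus RBM is not APX-hard unless P${}={}$NP, which answers a question of Chan,
Megow, van Stee, and Sitters. A fully polynomial scheme would imply P${}={}$NP.
\end{abstract}

\section{Introduction}

\paragraph{Problem statement and motivation.}
An instance of RBM is a sequence of $n$ colored items and a buffer size $k$.
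The items enter the buffer in order, and an item must leave a full buffer
before the next one enters. Equivalently, we choose a permutation of the items
in which item $i$ has position at least $i-k+1$. We wish to minimize the number
of adjacent pairs of different colors. The model was proposed
in~\cite{RSW02}. It describes a station that pays a setup cost whenever the
type of its work changes, such as a paint shop with a small parking area in
front of it.

\paragraph{Our results.}
We prove that RBM has a polynomial time approximation scheme when $k$ is part
of the input (Theorem~\ref{thm: main}). The optimum is an integer that is at
most $n$, so NP-hardness excludes a fully polynomial scheme unless P${}={}$NP.

There are two main obstacles. The optimum is sensitive to the buffer size, so
rounding errors cannot be charged to a fixed fraction of the buffer. Also, a
local decision may leave behind a few items whose cost is felt much later, at
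any of $\Theta(\log n)$ scales. A polynomial dynamic program can spend only a
constant number of bits per scale.

Our proof has three parts. First, we compute a reference profile such that some
near-optimal schedule always has unused space proportional to its deviation from
the reference, apart from constantly many colors. Second, we use this space to
decompose time into a hierarchy of cells. A solution for a cell takes over the
future of the items that it leaves behind, and $O(\log n)$ bits suffice to
evaluate their effect on all enclosing cells. Third, we search over such
decompositions while keeping polynomially many partial solutions. They are
selected by convex quadratic objectives, for which the errors of successive
levels do not pile up.

\paragraph{Previous work.}
RBM was first studied online~\cite{RSW02,EW05,ACER11}, where the optimal
randomized competitive ratio is $\Theta(\log\log k)$~\cite{ACER11,AR13b}. The
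offline problem is NP-hard~\cite{CMSS10,AKM12}, and the question of APX-hardness
is raised in~\cite{CMSS10}. Avigdor-Elgrabli and Rabani~\cite{AR13} obtained a
ratio below $135$ by rounding a linear program. The best earlier ratio that we
know of, about $66$, is due to Im and Moseley~\cite{IM14}. See~\cite{IM14,IM15}
for non-uniform costs and~\cite{EW05,CMSS10,BCU12} for algorithms with a larger
buffer. Enlarging the buffer by a constant factor can lower the optimum by a
factor of $\Omega(\log k)$~\cite{Abo08}.

We use the algorithm of~\cite{AR13} as a black box, and we index schedules by
input time as in~\cite{CMSS10}. Creating unused capacity to absorb rounding
errors is an idea from work on unsplittable flow on a path~\cite{GMWZ17,GMW22},
where randomized rounding of the state of a dynamic program also
appears~\cite{GMW22}. Our reference is inspired by stable lotteries in committee
selection~\cite{CJMW19,JMW19}. We also use proportionally fair
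prices~\cite{Kel97} and the shifting technique~\cite{HM85}.

\section{The Algorithm}

Let $1/\eps\ge10$ be an integer, and assume that $k\le n$. Let $Z$ be the least
number of maximal monochromatic blocks in an output sequence. This is one more
than the least number of color changes. The notation $O(\cdot)$ and the word
``constant'' allow dependence on $\eps$. A quantity is \emph{negligible} if it is
at most an absolute constant times $\eps Z$. We write $x^+=\max\{x,0\}$.

Item $i$ arrives at time $i$. Let $N_c(t)$ be the number of items of color $c$
that arrive by time $t$. The $s$-th of them has \emph{rank} $s$ and arrives at
time $\alpha_c(s)$, with $\alpha_c(0)=0$.

A \emph{run} is a triple $(c,x,y)$ with integers $0\le x\le y\le n$. Its
\emph{count} at a time $t>x$ is $N_c(\min\{t,y\})$. Runs are \emph{compatible}
if, of any two, one ends no later than the other starts. An \emph{order} is a
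pair $(c,s)$. It is executed at the first time $x\ge\alpha_c(s)$ that is not
interior to a run, and it has count $s$ at all times $t>x$. A \emph{schedule}
consists of compatible runs and of orders, and its cost is their total number.
Let $S_c(t)$ be the largest count of color $c$ at time $t$, or $0$ if there is
none. The schedule is \emph{feasible} if
$$
\sum_c S_c(t)\ge d(t)\quad(1\le t\le n+1),\qquad
\text{where } d(t)=t-k+1\text{ for }t\le n,\text{ and } d(n+1)=n .
$$

\begin{proposition}\label{pr: model}
An output sequence with $z$ blocks gives a feasible schedule of $z$ runs, all of
positive length except for runs at time $n$. A feasible schedule of cost $z$
gives an output sequence with at most $z$ blocks.
\end{proposition}

\begin{proof}
Assign time $j+k-1$ to output position $j$. A block with times $x+1,\dots,y$
gives the run from $\min\{x,n\}$ to $\min\{y,n\}$. Conversely, replace the orders
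by runs of length zero and sort all runs by time. Let each run $(c,x,y)$ output,
in order of arrival, the remaining items of color $c$ that arrive by time $y$.
If it outputs item $i$, the position of $i$ is at least
$\sum_{c'} S_{c'}(\max\{i,x\})\ge i-k+1$.
\end{proof}

Our main result is as follows.

\begin{theorem}\label{thm: main}
For every $\eps>0$ there is a deterministic algorithm that, given $n$ items and
any buffer size $k$, computes in time $n^{O(1)}$ a feasible output sequence with
at most $1+\eps$ times the minimum number of color changes. The exponent depends
only on $\eps$.
\end{theorem}

Schedules of constant cost can be enumerated, so we assume that $Z$, and hence
$n$, exceeds a large constant. The algorithm uses constants $q,W,\zeta$ that are
fixed in the analysis. It constructs polynomially many references, builds a pool
of objects for each, and returns the cheapest feasible schedule in any pool.

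\paragraph{References.}
The deterministic polynomial time algorithm of~\cite{AR13} gives a schedule $A$,
of the form in Proposition~\ref{pr: model}, whose cost is at most an absolute
constant times $Z$. Choose times $0=\tau_0<\dots<\tau_{m-1}=n<\tau_m=n+1$, none
interior to a run of $A$, so that each \emph{window} $(\tau_{w-1},\tau_w]$
contains at most $\eps^{-3}$ runs of positive length and
$m\le\eps^3\,\mathrm{cost}(A)+2$. Let $A_w$ be the set of colors of these runs.

Given prices $p_w>0$ for the windows $w<m$, we scan each color $c$, starting with
$a=0$. We find the least $e<m$ such that, for some $v$ with $a<v<e$,
$$
(N_c(\tau_v)-N_c(\tau_a))\cdot(p_{v+1}+\dots+p_e)\ge1 .
$$
We record the \emph{witness} $(c,a,v,e)$ and continue from $a=e$. The
\emph{share} of this witness at $w\in(v,e]$ is $p_w/(p_{v+1}+\dots+p_e)$. Let
$h_w$ be the sum of all shares at $w$.

Put $M=\eps^{-5}$, $V=(n+M)^2$, and $\ell=\lceil\log_2 n\rceil$. Starting with
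$x_w=0$, we perform $T=(\ell+1)V$ rounds. A round computes the witnesses for the
prices $p_w=2^{\lfloor x_w/V\rfloor-\ell}$ and then replaces $x_w$ by
$\min\{\ell V,\ x_w+M-\lceil h_w\rceil\}$.

Every choice of $2/\eps$ rounds gives a \emph{reference} $R$, which is a set of
pairs called \emph{events}. It contains $(c,n)$ for every color, $(c,\tau_{w-1})$
and $(c,\tau_w)$ for $c\in A_w$, and $(c,\tau_{e-1})$ and $(c,\tau_e)$ for every
witness of a chosen round. Events at time $0$ are omitted. Finally, we split every
color into new colors after each $q$-th event. A schedule for the new colors gives
one for the old colors. Now every color has at most $q$ events, and all its items
arrive by its last event.

\paragraph{The pool.}
An \emph{object} is a tuple of sets of runs, orders, and annotations, of size at
most a fixed polynomial. Its cost is the number of runs and orders. An
\emph{operation} maps a constant number of objects, possibly none, to an object.
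A \emph{test} accepts some objects. It has $O(\log n)$ \emph{coordinates} $e$,
each with a capacity $\cp(e)$, and it assigns to each accepted object a
\emph{usage} $u_e$ with $|u_e|\le\cp(e)$.

Section~\ref{sec: analysis} specifies polynomial time programs for our tests and
operations. Each reads the instance, $R$, and $O(\log n)$ bits of advice. The
algorithm tries all advice strings. Meaningless strings do no harm, because
feasibility is checked at the end.

An \emph{objective} for a test is a function $\EE[\mathrm{cost}]+\sum_e\phi_e$ of
a distribution over accepted objects. To specify $\phi_e$, take a power of two
$n_e\ge\cp(e)$, and put $g_e=\zeta n_e$ and $w_e=2W/n_e$.
\begin{itemize}
\item If $\cp(e)>g_e$, then $e$ is \emph{heavy} and
$\phi_e=w_e\left(2(\EE u_e-\beta_e)^2+\Var u_e\right)$. The target $\beta_e$ is
$\pm(2n_e-\cp(e))$ or a multiple of $g_e$ between these two values.
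\item Otherwise $e$ is \emph{light} and $\phi_e=-4w_e\beta_e\EE u_e$. The target
is a multiple of $g_e$ in $[-2n_e,2n_e]$.
\end{itemize}
There are only constantly many choices of $\phi_e$, since $n_e$ has constantly
many values in the heavy case and cancels in the light case. So a test has
polynomially many objectives.

The pool is initially empty. In each of polynomially many iterations, we apply
all operations to all tuples from the pool. For every test and objective, we then
minimize the objective over distributions on the accepted old and new objects, and
add the support of a minimizer to the pool. The objective is a linear function
plus $\sum_{e\text{ heavy}}w_e(\EE u_e)^2$. This is a convex quadratic program,
and such programs can be solved exactly in polynomial time~\cite{KTK80}. After
fixing the means $\EE u_e$ it is a linear program, so we can take a minimizer with
support $O(\log n)$. The running time is therefore polynomial.

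\section{Analysis}\label{sec: analysis}

We first show that the pool competes with any suitable tree of operations. The
rest of the section constructs such a tree from an optimal schedule.

\begin{definition}
A \emph{derivation} is a rooted tree of polynomial height with a test and an
operation at each node. The operation maps any objects accepted at the children
to an object accepted at the node. Each coordinate $e$ has a size $n_e$, which is
a power of two, and a \emph{closing node}, which has one child. It is a coordinate
of exactly the proper descendants of that node. The \emph{ideal} cost and usage
$\bar u$ of a node are the sums over the objects produced at the leaves below it.
We require:
\begin{enumerate}
\item At an internal node that has coordinate $e$, the usage of the output is the
sum of the usages of the inputs, and the capacity is at least the sum of the
children's capacities. All capacities of $e$ are at most $n_e$.
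\item At an internal node $v$, the cost of the output exceeds the total cost of
the inputs by at most $\pi_v+\sum_e W(u_e-\bar u_e)^2/n_e$. Here $\pi_v$ is a fixed
number, $e$ ranges over the coordinates closed at $v$, and the usages are those at
the child.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lm: pool}
For every derivation, the final pool contains an object accepted at the root whose
cost is at most the ideal cost plus $\sum_v\pi_v+60W\zeta\sum_e n_e$.
\end{lemma}

\begin{proof}
We show by induction that, for every node $v$ and every choice of targets, the
pool eventually supports a distribution on accepted objects whose objective exceeds
the ideal value by at most an error that depends only on $v$. The ideal value is
computed from the ideal cost and usage, with zero variance. At a leaf the error is
zero. We drop the index $e$ when considering one coordinate.

First we extend such a guarantee to the quadratic form with any real target
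$\beta$, where $|\beta|\le2n_e-\cp_v$. For a light coordinate, round $\beta$ to the
nearest allowed target. Up to an additive constant, the two forms differ by at most
$5wg\cp_v$, so we lose at most $10wg\cp_v$. For the heavy coordinates, round $\beta$
randomly to a neighboring allowed target $b$ with $\EE b=\beta$, and mix the
resulting distributions. Let $m_b$ and $v_b$ be their means and variances. As
$\Var m_b\le2\Var(m_b-b)+2\Var b$,
$$
2(\EE m_b-\beta)^2+\EE v_b+\Var m_b\le\EE\left[2(m_b-b)^2+v_b\right]+2\Var b .
$$
Also $\EE(\bar u-b)^2=(\bar u-\beta)^2+\Var b$. So we lose at most $4w\Var b$, which
is at most $4wg$ times the distance from $\beta$ to the nearest allowed target.

Let $v$ be a node that closes no coordinate, with children $v_1,\dots,v_p$. A
coordinate that is light at $v$ is light at the children and keeps its target.
For a heavy coordinate with target $\beta$, treat the children in turn and give
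$v_i$ the real target
$$
\beta_i=\beta-\sum_{l<i}m_l-\sum_{l>i}\bar u(v_l),
$$
where $m_l$ is the mean of the distribution already chosen for $v_l$. Then
$|\beta_i|\le2n_e-\cp_{v_i}$, and $\beta_i$ is within
$\min\{g,2(\cp_v-\cp_{v_i})\}$ of an allowed target if the coordinate is heavy at
$v_i$. Apply the operation to independent samples. The variances add, and the
squares telescope because $\bar u(v_i)-\beta_i=m_{i-1}-\beta_{i-1}$. This proves the
guarantee at $v$, with the children's errors and the losses above. The minimizer
stored by the algorithm is no worse.

Fix a coordinate. The light children of heavy nodes have total capacity at most
$n_e$. The differences $\cp_v-\cp_{v_i}$, over nodes with exactly one heavy child
$v_i$, sum to at most $n_e$. There are at most $2n_e/g$ other heavy children. So the
total loss is at most $26wgn_e=52W\zeta n_e$.

At the closing node, give a heavy coordinate the allowed target nearest to
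$\bar u$. Its term in the objective pays for $\EE\, W(u-\bar u)^2/n_e$ with a loss of
at most $3wg^2$. Give a light coordinate target $0$; then $|u-\bar u|\le2g$. In
either case we lose at most $6W\zeta^2n_e$. At the root the objective is the
expected cost.
\end{proof}

\paragraph{Creating slack.}
We identify an event with its time. Let $\rho_c(t)=N_c(r)$ for the last event
$r\le t$ of $c$, or $0$ if there is none. The values of $\rho_c$ are the
\emph{marks} of $c$, and the orders $(c,N_c(r))$ at its events are its
\emph{reference orders}. The events cut $[0,n+1)$ into \emph{pieces} $[r^-,r^+)$
of $c$.

\begin{definition}
A \emph{tame schedule} has a set of integer \emph{instants} that includes all
$\tau_w$. The open intervals between consecutive instants are \emph{atoms}. Each
atom is assigned at most $\Lambda=2\eps^{-5}$ compatible runs within its closure,
and their colors are \emph{local} at the atom. The last atom has no runs.

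Each color has a sequence of \emph{services} with nondecreasing positions and
counts. A service is of one of two kinds. An order $(c,s)$ is positioned at an
instant $x\ge\alpha_c(s)$ and belongs to the piece containing $x$. The \emph{local
service} of a color that is local at an atom is positioned at the right end of the
atom and belongs to the piece containing the atom. Its count is at most that of the
color's runs in the atom. The \emph{excess} of a service is its count minus
$\rho_c(r^-)$, and it must be nonnegative.

A local color without a local service must be \emph{pinned}: the window is one of
its pieces, and the only service of that piece is an order at its left end.
\end{definition}

The cost is the number of runs and orders. The \emph{times of} an interval with
ends $x,y$ are the integers $x<t\le y$. For an atom $j$ with left end $x$, let
$D_c(j)=\rho_c(x)-s$, where $s$ is the last count positioned at or before $x$ (or
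$0$). At a time $t$ of $j$, we let $S_c(t)$ be the larger of $s$ and the count of
the runs of $c$ in $j$, the latter capped by the count of the local service if
there is one. Ranks in $(s,\rho_c(x)]$ are \emph{late} at $j$, and ranks in
$(\rho_c(x),s]$ are \emph{early}.

\begin{lemma}\label{lm: slack}
For suitable constants $q,C_0$, one of the references has $|R|=O(Z)$ and admits a
tame schedule $X$ with the following properties. Its number of atoms and
$\mathrm{cost}(X)-Z$ are negligible. There are $\sigma_j\in[\frac12,n]$ such that,
for every atom $j$ and every time $t$ of $j$,
\begin{align}
\sum_cS_c(t)&\ge d(t)+\sigma_j-\tfrac12,\label{eq: slack}\\
\sum_c(-D_c(j))^++\sum_{c\text{ not local at }j}D_c(j)^+&\le C_0\sigma_j.
\label{eq: load}
\end{align}
\end{lemma}

\begin{proof}
We work with the original colors until the last step. We take $\sigma_j$ to be the
largest number that satisfies~\eqref{eq: slack}.

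\emph{Shares.} A share at $w$ is at most $1$ and at most
$p_w(N_c(\tau_v)-N_c(\tau_a))$. Hence $h_w\le np_w\le n$. So $x_w$ increases
whenever it is below $V$, and it never becomes negative. It follows that $h_w$ is
at most $M$ on average, so an average round has at most $Mm$ witnesses.

Let $\mu_w$ be a median of the values of $p_w$, and suppose $\mu_w\le1/8$. Let $F$
have derivative $1$ on the values of $x_w$ with $p_w\le\mu_w$, let the derivative
fall linearly to $0$ over the next $V$ values, and let it be $0$ afterwards. In a
round, $F(x_w)$ grows by at least $F'(x_w)(M-1-h_w)-\frac12$. Its total growth is at
most $T$. Therefore the rounds with $p_w\le2\mu_w$ have total share at least $MT/4$
at $w$.

\emph{Most windows.} Cut the runs of an optimal schedule at the window boundaries,
and treat its runs at time $n$ as orders. Regard each window as one atom, with a
local service of full count for each local color. A witness $(c,a,v,e)$ is
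\emph{hit} if $c$ has a run in one of the windows $a+1,\dots,e$. At most $2Z$
witnesses are hit in a round. So all but $16Z/M$ of the windows with $\mu_w\le1/8$
retain a share of $MT/8$ from witnesses that are not hit, in rounds with
$p_w\le2\mu_w$.

Independently for each color, with probability $\eps^3$, pick a random round and
add the order $(c,N_c(\tau_v))$ at $\tau_v$ for each of its witnesses. The expected
cost is at most $\eps^3Mm$, which is negligible. In a window that retained its
share, the selected share is a sum of independent variables in $[0,1]$ with mean
at least $\eps^{-2}/8$. By Chebyshev's inequality it is at least $1$ with
probability at least $1-32\eps^2$. In that case $\sum_cS_c(t)$ grows by at least
$1/(2\mu_w)$ throughout the window. If $\mu_w\ge1/4$, then
$\sigma_w\ge\frac12\ge1/(8\mu_w)$ anyway.

Choose the $2/\eps$ rounds that define $R$ at random. Then $\EE|R|=O(Z)$, and with
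probability at least $1-\eps^2$ one of them has $p_w\ge\mu_w$. Fix a chosen round
and a service of $c$. The windows in which this service makes $D_c$ negative are
consecutive and lie in its piece. By the choice of the least $e$ in the scan, their
total price times the excess of the service is less than $1$. Thus
$\sum_wp_w\sum_c(-D_c(w))^+$ is at most the number of services.

Call $w$ \emph{normal} if it has at most $\eps^{-5}$ runs, $\sigma_w\ge1/(8\mu_w)$,
and $\mu_w\sum_c(-D_c(w))^+\le\eps^{-6}$. The last window, where $D=0$, is also
normal. By Markov's inequality we can fix the random choices so that the added
cost is negligible, $|R|=O(Z)$, and the number of other windows is at most an
absolute constant times $\eps^5Z$.

\emph{The other windows.} We treat them from left to right. Divide window $w$ into
atoms of $\eps^{-4}$ runs each, the last possibly with fewer. Pin the colors of
$A_w$, give them reference orders at both ends of the window, and give each a run
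of length zero at the start of every atom. Let $Q_j^-$ and $Q_j^+$ be the two sums
in~\eqref{eq: load}.

If some atom has $Q_j^->2Q_j^+$, take the first one. At its left end, add orders
that raise to $\rho_c$ the counts of its local colors, where these are lower. Make
the rest of the window one atom. In it, use the runs of $A$, preceded by runs of
length zero for $A_w$. Replace the discarded runs by orders at $\tau_w$, with the
larger of the old count at $\tau_w$ and $\rho_c(\tau_w)$. The count of $A$ in this
window is at most $\rho_c$ for each $c\notin A_w$. So the new atom has
$\sum_cS_c(t)\ge d(t)+Q_j^--Q_j^+\ge d(t)+Q_j^-/2$.

These changes cost at most $5\eps^{-4}$ per window plus $\eps$ per run, which is
negligible. They neither lower a count nor create an early rank in a later window.
Now every atom has $Q_j^-\le2Q_j^+$ or $Q_j^-=O(\sigma_j)$.

\emph{Late ranks.} Adding the reference order at the last event of $c$ before $j$
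raises $S_c$ by $D_c(j)^+$ throughout $j$, if $c$ is not local there. Choose a
constant $\eta>0$ with $\eta|R|\le\eps Z$. Taking every reference order with weight
$\eta$ gives a fractional gain of $\eta Q_j^+$ at every atom. An optimal vertex of
this covering program has at most one fractional variable per atom. Rounding it up
has negligible cost and gives $\sigma_j\ge\eta Q_j^+$, for the values $Q_j^+$ before
this step. This proves~\eqref{eq: load}.

Finally, let $q=\lceil1/\eta\rceil$, add the reference orders at the events where
colors are split, and merge duplicate orders.
\end{proof}

\paragraph{Prices on atoms.}
From now on the numbers $\sigma_j$ are fixed. For prices $\lambda_j\ge0$, let
$\lambda(I)$ be the total price of the atoms in an interval $I$. The \emph{mass} of
$\lambda$ is $\sum_j\lambda_j\sigma_j$.

\begin{lemma}\label{lm: prices}
(a) For any $p$ nonempty intervals of atoms, there are prices of mass $p$ with
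$\sum_{I\ni j}1/\lambda(I)\le\sigma_j$ for all $j$.

(b) For any $p$ pairs $(x,H)$ of an instant and a positive number, there are prices
of mass at most $4p$ with $\sum_{(x,H)}H/(1+H\lambda[x,j])^2\le\sigma_j$ for all $j$.
Here $\lambda[x,j]$ is the price of $j$ and of the atoms between $x$ and $j$.
\end{lemma}

\begin{proof}
Part (a) states the optimality conditions for maximizing
$\sum_I\ln\lambda(I)-\sum_j\lambda_j\sigma_j$. For (b), go from left to right and
take the least $\lambda_j\ge0$ for which the pairs to the left of $j$ contribute at
most $\sigma_j/2$. Equality holds when $\lambda_j>0$, so the mass is at most
$2\sum_{(x,H)}\int_0^\infty H(1+Hy)^{-2}dy=2p$. Add the prices obtained in the
opposite direction.
\end{proof}

We next move some services to positions that can be described briefly. The
\emph{horizon} $\hor(f)$ of a service $f$ in a piece $[r^-,r^+)$ is the position of
the next service, if there is one and $f$ is last in its piece. Otherwise it is
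$r^+$. Let $\lfloor s\rfloor_\eta$ be the largest integer at most $s$ that is a mark
or a multiple of $\eta$.

Apply Lemma~\ref{lm: prices}(a) to the pieces to get $\lambda^0$. A service of excess
$y$ is \emph{small} if $y\lambda^0([r^-,r^+])\le C_1$, for a constant $C_1$ chosen
below. For $i=1,\dots,q+1$, process the $i$-th piece from the end of every color.
Let $I=[r^-,\hor(f)]$ for its last service $f$, if any. Apply
Lemma~\ref{lm: prices}(a) to these intervals to get $\lambda^i$. Replace the count
$s$ of each small service by $\lfloor s\rfloor_\eta$. Here $\eta$ is the largest
power of two that is at most
$$
\frac1{2(q+2)(\lambda^0+\lambda^i)(I)}\ \text{ for the last service,}\qquad
\frac1{2(q+2)\lambda^0([r^-,r^+])}\ \text{ for the others.}
$$
Move a small service with new count $s$ to the first instant at or after
$\max\{r^-,\alpha_c(s)\}$. A local service that moves becomes an order, and its runs
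are deleted.

The result, which we again call $X$, is tame and costs no more. A count drops only
on the interval that defines its $\eta$, so $\sum_cS_c(t)$ drops by at most
$\sigma_j/2$. The number of early ranks grows by at most $C_1\sigma_j$. Hence
\begin{equation}\label{eq: half}
\sum_cS_c(t)\ge d(t)+\sigma_j/2-\tfrac12,
\end{equation}
and~\eqref{eq: load} holds with $C_0'=C_0+C_1+1$ in place of $C_0$.

The first and last services of each piece are \emph{key}. The last key count before
an atom is at least the smaller of the last count and $\rho_c$. A \emph{span} of $c$
is an interval from an event of $c$ to a later event or a later position of a key
service of $c$. A \emph{cohort} is a maximal set of ranks of one color that are first
covered by the same event and by the same service. Its \emph{endpoints} are that
event and the position of that service. There are $O(Z)$ spans and cohorts.

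Apply Lemma~\ref{lm: prices}(a) to the spans to get $\lambda'$, and put
$H_I=1/\lambda'(I)$. Apply part (b) to get $\lambda''$, using the pair $(x,H_I)$ at the
left end of each span $I$, and the pair $(x,100h)$ at each endpoint of each cohort of
size $h$. Our final prices are
$$
\lambda_j=1/\sigma_j+\textstyle\sum_{i=0}^{q+1}\lambda_j^i+\lambda_j'+\lambda_j'' .
$$
Their mass is at most $C_*Z$, for a constant $C_*$ that does not depend on $C_1$.

Call a number \emph{rare} if its product with $q^2$ is negligible. A service that is
not small is \emph{long} if its excess times the price of the rest of its piece is at
least $C_1-1$. By~\eqref{eq: load} for the schedule before the moves, at most
$C_0C_*Z/(C_1-1)$ pieces contain a long service. We choose $C_1$ so that this number
is rare.

\paragraph{Cells.}
Put $G=20C_0'$ and $\delta=1/(100(G+\Lambda))$. Let $\Theta$ be a large power of two.
Let $\theta_0$ be $2^{\varphi}$ times the largest power of two that is at most $n^{-2}$,
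where $\varphi$ is uniform in $\{0,\dots,\log_2\Theta-1\}$. Put
$\theta_b=\theta_0\Theta^b$, up to the first $b$ with $\theta_b>n$.

Lay out the atoms on a line as consecutive half-open intervals of lengths
$\lambda_j$, and choose $\xi$ uniformly in $[0,\delta/\theta_0)$. For $b\ge1$, an atom is
\emph{$b$-cut} if its interval meets $\xi+(\delta/\theta_b)\mathbb{Z}$. No atom is $0$-cut.
The \emph{cells} of depth $b$ are the components of $[0,n+1]$ after removing the
$b$-cut atoms. They are closed intervals, possibly single instants. As $n$ is large,
every cell $J$ of depth $b$, including the root, satisfies
\begin{equation}\label{eq: length}
\lambda(J)\le\delta/\theta_b .
\end{equation}
The cells form a tree of depth $O(\log n)$. The \emph{parts} of a cell are its
children and the atoms between them; there are at most $2\Theta+1$. The \emph{flanks}
of a cell are the atoms immediately to its left and right. At the last depth all
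atoms are cut, so each atom is a part of exactly one cell. Let $\bx(x,y)$ be the
deepest cell that contains $x$ and $y$. In this notation, and when we say that a
cell contains a service, a service stands for its position.

An \emph{accident} is a triple $(c,j,b)$ such that $j$ is $b$-cut,
$|D_c(j)|\ge\theta_b/4$, and either $D_c(j)<0$ or $c$ is not local at $j$. Given
$\varphi$, the atom is $b$-cut with probability at most $\lambda_j\theta_b/\delta$.
Averaging over $\varphi$, the expected number of accidents is at most
$8C_0'C_*Z/(\delta\log_2\Theta)$. We choose $\Theta$ so that this is rare.

A span $I$ whose box has depth $b$ is \emph{good} if $H_I\lambda(I)\le C_2$ and
$\lambda(I)\ge\delta/(C_2\theta_{b+1})$. As $\sum_IH_I\lambda(I)\le C_*Z$, at most
$C_*Z/C_2$ spans violate the first condition. A span that violates the second meets
the finest grid of spacing greater than $C_2\lambda(I)$, which has probability at most
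$1/C_2$. We choose $C_2$, and then fix $\varphi$ and $\xi$, so that the numbers of
accidents and of spans that are not good are rare.

A good span with box $B$ of depth $b$ has $H_I\ge1/\lambda(I)\ge\theta_b$ and
$H_I\lambda(B)\le\Theta C_2^2$. Let $\spn(B)$ be the number of spans with box $B$, and put
$C_3=2\Theta(1+\Theta C_2^2)^2$. By Lemma~\ref{lm: prices}(b), for every atom $j$,
\begin{equation}\label{eq: funds}
\sum_B\theta_{b(B)+1}\spn(B)\le C_3\sigma_j ,
\end{equation}
where $b(B)$ is the depth, and $B$ ranges over the cells that contain $j$ and in which
at least half of the spans are good. Let $\gamma\le1/(100(q+2)C_3)$ be a constant
power of two.

\paragraph{Queries.}
A \emph{query} is a pair $(r,u)$ of an event of a color $c$ and a later time. Its
\emph{answer} is the depth of $\bx(r,u)$ and the index of the part of that cell that
contains $u$. The queries of generation $0$ are those in which $u$ is an event of $c$.
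A query $(r,u)$ of generation $i\le q+1$, with a box of depth $b$, spawns queries
$(r,\alpha_c(s))$ of generation $i+1$. It does so for each integer $s$ with
$r<\alpha_c(s)\le u$ that is a mark, or is a multiple of $\gamma\theta_b$ within
$\lceil\theta_{b+1}\rceil$ of a mark. Each event has $O(1)$ queries, which we count with
multiplicity.

\begin{lemma}\label{lm: table}
For any constant $\eta>0$, we can declare all but $\eta|R|$ queries \emph{answered} so
that the following holds. For every time $y$, the answered queries $(r,u)$ with
$r\le y<u$, and their answers, can be computed in polynomial time from the instance,
$R$, and $O(\log n)$ bits.
\end{lemma}

\begin{proof}
Number the events in order of time. Consider a query whose event has number $x$, and
let $x'$ be the number of events up to time $u$. It has \emph{scale} $i\ge1$ if
$4\cdot2^i\le x'-x<8\cdot2^i$, and scale $0$ if $x'-x<8$. Only $O(1)$ queries of scale $0$
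cross $y$, and we write them out with their answers.

For $i\ge1$, group $(i,a)$ consists of the queries of scale $i$ with
$a2^i<x\le(a+1)2^i$. In units of $2^i$, its \emph{core} is the interval of event numbers
$(a+2,a+3]$, its \emph{range} is $(a,a+9]$, and its \emph{zone} is $(a-1,a+10]$. We
consider only groups whose core lies in $[1,|R|]$. Let $\beta(\cdot)$ be the depth of the
deepest cell containing an interval of events, or $0$ if the interval leaves
$[1,|R|]$. The box of each query in the group contains the core, and its depth lies
between $\beta(\mathrm{zone})$ and $\beta(\mathrm{core})$. Put
$\omega=1+\beta(\mathrm{core})-\beta(\mathrm{zone})$.

A cell with $g$ events contains the core but not the zone for $O(1)$ groups of each
scale with $2^i\le g$, and for no others. Summing over all cells gives
$\sum2^i\omega=O(|R|\log n)$, where the sum is over groups.

Discard a group of scale $i$ if the groups of scale at least $i$ whose ranges meet its
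range have total $\omega$ more than $C\log n$. An event that owns a query of such a
group is within $9\cdot2^{i'}$ of the range of each of those groups, where $i'$ is that
group's scale. By Markov's inequality there are $O(|R|/C)$ such events. For any event
number, the remaining groups whose ranges contain it have total $\omega$ at most
$C\log n$, as one sees from a group of least scale among them.

We encode one generation at a time, considering only queries spawned by answered
queries. The parent of a query has the same event and no smaller scale, so the range
of its group contains the range of the query's group. We may thus assume that the
decoder knows the $Q$ current queries of a group.

Let $p$ be the time of the first event of the core. The depth of $\bx(r,u)$ is the
smaller of the depths of $\bx(r,p)$ and $\bx(p,u)$. Cap both at $\beta(\mathrm{core})+1$.
The first is monotone in $r$. The second, together with the index of the part
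containing $u$ when the depth is below the cap, is monotone in $u$. Each takes
$O(\omega)$ values. For each of the two, sort the queries and record the value at the
first, the last, and every $\lceil Q/(C\omega)\rceil$-th query. A monotone sequence of
$O(C\omega)$ such values takes $O(C\omega)$ bits, given $\beta(\mathrm{zone})$. Also record
the index of the part containing $p$ at each of the $\omega$ depths. A query is answered
if, in both sorted lists, it is recorded or lies between two equal records. All but
$O(Q/C)$ queries are answered. For a large constant $C$, the total number of queries
left unanswered, including descendants, is at most $\eta|R|$.

For time $y$, let $x$ be the number of events up to $y$. We need the groups whose ranges
contain $x$. There are $O(1)$ per scale, and their records take $O(\log n)$ bits. Their
zones at scale $i+4$ contain their zones at scale $i$. So the numbers
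$\beta(\mathrm{zone})$ form $O(1)$ monotone sequences, and they too take $O(\log n)$ bits.
\end{proof}

For a cell $B$ with $\spn(B)>0$, let $n_B\ge1$ be the least power of two that is at least
the number of queries with box $B$. Then $\sum_Bn_B=O(Z)$. Call $B$ \emph{funded} if
$\spn(B)>0$, at least half of its spans are good, and $n_B\le C_4\spn(B)$. We choose $C_4$
so that the number of spans whose boxes are not funded is rare. Let
$\gamma'\le1/(40(q+1)C_3C_4)$ be a constant power of two.

A color \emph{fails} if it has an unanswered query. It also fails if some cell contains
an event of the color and has, as a part, an atom at which the color is local, with
more than $C_5\log n$ events between the two. Each event lies in $O(\log n)$ cells, and
$O(1)$ colors are local at the atoms that are parts of one cell. So $O(|R|/C_5)$ colors
fail in the second way. We choose $C_5$ and the constant in Lemma~\ref{lm: table} so that
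the number of failed colors is rare and
\begin{equation}\label{eq: failed}
\frac{q+2\Theta+1}{\gamma'}\cdot(\text{number of queries of failed colors})\le\eps Z .
\end{equation}

We \emph{reset} every color that fails, or has an accident, a long service, or a span
whose box is not funded. This means that we add its reference orders to $X$ and regard
them as its only key services. The number of reset colors is rare. Early ranks and
\eqref{eq: half} are unaffected, and we keep the spans and cohorts defined above.

Let $f$ be a key service with count $s$. If $\bx(f,\hor(f))$ is the box of a span of its
color and has depth $b$, the \emph{trimmed count} of $f$ is $\lfloor s\rfloor_{\gamma\theta_b}$.
Otherwise it is $s$. Marks are never changed by trimming.

A color $c$ is \emph{open} in a cell $J$ of depth $b$ if $\rho_c$ jumps by at least
$\theta_b$ at an event in $J$. Let $a_c(J)$ be the value of $\rho_c$ just before the first such
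jump. A service is \emph{before} a part $P$ if its position is to the left of $P$, or if
$P$ is a cell and it is a local service of the left flank of $P$.

\begin{claim}\label{cl: locate}
Let $c$ be a color that is not reset. In (a) and (b), let $f$ be a key service of $c$ with
count $s$ in the piece $[r^-,r^+)$.
\begin{enumerate}
\item[(a)] Suppose that a cell of depth $b$ contains $f$ but not $\hor(f)$. If its right
flank lies in the piece, or $c$ is not local there, then $s$ is within $\theta_b/4$ of a mark.
\item[(b)] Let $r\le r^-$ be an event of $c$. Either $\bx(r,f)=\bx(r,r')$ for an event
$r'\in\{r^-,r^+\}$, or all of the following hold: $\alpha_c(s)>r^-$;
$\bx(r,f)=\bx(r,\alpha_c(s))$; the right flank of this cell lies in the piece; and $s$ is a
mark or a multiple of $\gamma\theta_{b'}$, where $b'$ is the depth of $\bx(r,\hor(f))$.
\item[(c)] If a cell contains an event and a service of $c$ before its part $P$, then it
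contains a key service before $P$. If $c$ is open in $J$ and is not local at its right
flank, then $J$ contains a key service, and the last one has count greater than $a_c(J)$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Let $j$ be the flank. If it lies in the piece, then $0\le s-\rho_c(r^-)\le-D_c(j)$.
Otherwise $f$ is the last service before $j$, and $s+D_c(j)$ is a mark. In both cases use
the absence of accidents.

(b) Suppose the first alternative fails. A service in the last piece has excess $0$ and
was moved to $r^-$, so $r^+$ is an event. The cell $\bx(r,f)$, of depth $b$, contains
$r^-$ but not $r^+$. Its right flank lies in the piece, so the excess $y$ is less than
$\theta_b$. By~\eqref{eq: length}, $y\lambda([r^-,f])<1$. As $f$ is not long, it is small. Thus
its position is the first instant at or after $\alpha_c(s)>r^-$. The interval that defined
its rounding unit lies in $\bx(r,\hor(f))$. By~\eqref{eq: length}, that unit is a power of
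two that is at least $\gamma\theta_{b'}$.

(c) If the piece of the service starts in the cell, take its first service. Otherwise
take its last service, which is positioned no later than the event. For the second
assertion, suppose $J$ has depth $b$ and contains no service. Then $D_c$ grows by at least
$\theta_b$ from the left flank to the right flank, and one of them gives an accident.
(At the two ends of the input $D_c$ is $0$.) So $J$ contains a service, and by the same
argument as before a key service. The last key count is at least
$\rho_c-\theta_b/4>a_c(J)$, where $\rho_c$ is taken at the right end of $J$.
\end{proof}

\paragraph{Partial solutions.}
An open color is \emph{rigid} in $J$ if it does not fail and is local at an atom that is a
part of a proper ancestor of $J$. Other open colors are \emph{free}. A color that is open,
or free, in a cell is also open, or free, in its ancestors. The children of a cell in
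which $c$ is open are all rigid or all free for $c$.

For a rigid color, let $s_c(J)$ be the trimmed count of its last key service in $J$, or $0$
if there is none. Put $z_c(J)=\infty$ if $c$ is local at the right flank of $J$, and
$z_c(J)=s_c(J)$ otherwise. For a free color, $z_c(J)$ will be chosen by the solution. The
ranks for which $J$ is responsible are $I_c(J)=(a_c(J),z_c(J)]$. This set is empty if $c$ is
not open in $J$, and it is empty for atoms.

Let the atom $j$ be a part of a cell $B$ of depth $b$. The runs and the local service of $c$
in $j$ are \emph{kept} if $c$ is pinned, or the service has excess at least $\theta_b$, or the
service is key and $c$ is open in $B$. The \emph{initial counts} of a cell are the counts of
the kept local services of its left flank.

A \emph{partial solution} for a cell $J$ of depth $b$ consists of compatible runs in $J$
with no $\tau_w$ in their interiors, arbitrary orders, and a declaration for each free
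color, as defined below. Let $\hat S_c(t)$ be the largest count given by its runs, its
orders, and the initial counts. A count is \emph{secured} at an instant $x$ if these give
at least that count using only runs that end by $x$ and orders executed by $x$. At a time
$t$ of $J$, put
$$
\acc^J_c(t)=\bigl|\{i\in I_c(J):\hat S_c(t)<i\le\rho_c(t-1)\}\bigr|
-\bigl(\hat S_c(t)-\rho_c(t-1)-\theta_b\bigr)^+ .
$$
The test for $J$ requires that $s_c(J)$ be secured at the right end of $J$ for each rigid
color, that the declarations be valid, and that
\begin{equation}\label{eq: test}
d(t)-\sum_c\rho_c(t-1)+\sum_c\acc^J_c(t)\le\kappa(J)\qquad\text{at all times $t$ of $J$}.
\end{equation}
The budgets $\kappa(J)$ are chosen below.

Let $P$ be a part of a cell $B$ of depth $b$. Let $\rho_c(P)$ be the value of $\rho_c$ at the
right end of $P$ if $P$ is a cell, and at its left end if it is an atom. Put $h_c(P)=a_c(P)$
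if $c$ is open in $P$, and $h_c(P)=\rho_c(P)$ otherwise. Define
\begin{align*}
\low(P;s,z)&=(\min\{z,h_c(P)\}-s)^+,\\
\up(P;z)&=(\min\{z,\rho_c(P)\}-z_c(P))^+ &&\text{if $c$ is open in $P$, and $0$ otherwise},\\
\cre(P;s)&=\min\{(s-\rho_c(P)-\theta_b)^+,\ \theta_{b+1}-\theta_b\},\\
\tp(P;s)&=(s-\rho_c(P)-\theta_{b+1})^+ &&\text{if $P$ is an atom, and $0$ otherwise}.
\end{align*}
Put $\acc^P=0$ for an atom. Suppose that a solution for $B$ contains the runs and orders of
solutions for its children, and the kept runs of the atoms between them. Then at the
times of $P$,
\begin{equation}\label{eq: step}
\acc^B_c(t)-\acc^P_c(t)\le\low(P;s,z)+\up(P;z')-\cre(P;s')-\tp(P;s''),
\end{equation}
provided that $z,z'\ge z_c(B)$, that $s',s''$ are secured at the left end of $P$, and that $s$
is secured there or is at most $a_c(B)$. Indeed, the first two terms cover the unserved
ranks up to $\rho_c(P)$ in $I_c(B)\setminus I_c(P)$, and the last two account for lowering
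the threshold to $\theta_b$. The first two terms can be omitted if $c$ is not open in $B$, or
if the solution contains all reference orders of $c$.

A \emph{declaration} of $c$ in $J$ supplies these terms for the ancestors of $J$. It names
an event $r\in J$ of $c$ and a number $z_c(J)$. Go through the proper ancestors $B$ of $J$,
starting with the parent, and let $J_B$ be the child of $B$ that contains $J$. Stop after the
first $B$ in which $c$ is open in a child to the right of $J_B$. The \emph{section} in $B$
consists of the parts to the right of $J_B$, up to and including the first such child if
there is one. The declaration gives a number $z_B$, which is $\infty$ in the ancestor where
we stop, and counts $s_P,s'_P$ for each part of the section. Its \emph{declared charges} are
$$
\up(J_B;z_B)\ \text{ on }J_B,\qquad
\low(P;s_P,z_B)-\cre(P;s'_P)\ \text{ on each part $P$ of the section},
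$$
where $z_c(J_B)$ is the number declared for $J_B$. The declaration is \emph{valid} if:
\begin{enumerate}
\item The queries of generation $0$ from $r$ to times beyond $J$ are answered.
\item The count $z_c(J)$ is secured at the right end of $J$. Every other finite count is
secured there, or is at most the count $s$ of an order of the solution for which there is
an answered query $(r,u)$ with $u\ge\alpha_c(s)$. Here $u$ must be to the left of $P$ for
$s_P,s'_P$, and in $B$ for $z_B$.
\item All terms in $B$ are zero unless $B$ is funded and is the box of an answered query
of $r$. Each term is at most $(q+1)\theta_{b(B)+1}$. A credit on $P$ is zero unless an event of
$c$ in $B$ lies to the right of $P$.
\item If we never stop, the number declared for the root is $N_c(n)$.
\end{enumerate}
A solution that contains all reference orders of $c$ may instead make a \emph{safe}
declaration. In it all numbers $z$ are $\infty$, the terms $\low$ and $\up$ are omitted, and
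condition~4 is dropped. If it claims no credits, condition~1 is dropped as well.

There is one coordinate, of size $n_B$, for each part $P$ of each funded cell $B$. For a
proper descendant $J$ of $B$, the usage of a solution is its total declared charge on $P$,
divided by $(q+1)\theta_{b(B)+1}$. The capacity is the number of answered queries with box $B$
from events in $J$ of free colors.

To pass from the children to $B$, we add a \emph{supplement} for each color $c$. It is a set
of orders, together with a new declaration if $c$ is free in $B$ but in no child. If $c$ is
free in a child, $B$ inherits the declaration of the last such child. The count
\emph{guaranteed} at an end $x$ of a part of $B$ is the largest of the following: counts $s$ of
orders of the supplement with $\alpha_c(s)\le x$; initial counts of $B$; and numbers $s_c(J)$ of
rigid children and counts of kept local services of atoms, among the parts of $B$ that end
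by $x$. When evaluating a part $P$ we do not use $s_c(P)$ itself.

A part $P$ is \emph{delegated} if $B$ is funded, $c$ is free in a child to the left of $P$, and
$c$ has an event in $B$ to the right of $P$. Let $s$ be guaranteed at the left end of $P$. Let
$z=\infty$ if $c$ is free in some child, and $z=z_c(B)$ otherwise. The \emph{direct charge} on
$P$ is the sum of
\begin{itemize}
\item $\low(P;\max\{s,a_c(B)\},z)$, if $c$ is open in $B$ and is free in no child to the left of $P$;
\item $\up(P;z)$, if $c$ is rigid in $P$;
\item $-\cre(P;s)$, if $P$ is not delegated; and $-\tp(P;s)$.
\end{itemize}
A supplement is \emph{valid} if it guarantees $s_c(B)$ at the right end of $B$ when $c$ is rigid
in $B$, and its new declaration, if any, is valid with ``guaranteed'' in place of
``secured''. The direct and declared charges on $P$ together include each required
positive term of~\eqref{eq: step}, and each negative term at most once. So their sum is
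an upper bound on $\acc^B_c-\acc^P_c$.

\paragraph{The ideal supplements.}
We now distribute the services of $X$ among the supplements. The \emph{home} of a key service
is the deepest cell that contains it and in which its color is open. Unless the service is
a kept local service, we create an order with its trimmed count. If the color is free in no
earlier child of the home, the order goes into the supplement of the home. Otherwise it
goes into the supplement that created the declaration of the last such child.

A new declaration names any event of its color in the cell. If the color is not reset, $s_P$
is the trimmed count of the last key service before $P$, and each finite number $z$ is the
trimmed count of the last key service in the corresponding cell. A reset color makes safe
declarations, and adds its reference orders with each of them.

It remains to provide the credits. Let $P$ be a part of a cell $B$ of depth $b$, and let $f$ be
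the last service of $c$ before $P$, with count $s$. If $s\le\rho_c(P)+\theta_b$, we claim nothing.
Otherwise $s-\rho_c(P)$ is the excess of $f$, and we call $(f,B)$ a \emph{request}. If $f$ is key,
we use its trimmed count. If $f$ is a kept local service of a part of $B$ or of its left
flank, its count is already guaranteed. For any other request we do the following, once.
\begin{itemize}
\item If $P$ is not delegated, or the excess is greater than $\theta_{b+1}$, put $(c,s)$ into the
supplement of $B$.
\item If $P$ is delegated and $c$ does not fail, let
$s'_P=\lfloor\min\{s,\rho_c(P)+\lceil\theta_{b+1}\rceil\}\rfloor_{\gamma\theta_b}$. Put $(c,s'_P)$ into the
supplement that created the declaration responsible for $P$.
\end{itemize}
Failed colors declare no credits. We call the values $\cre(P;s)$ on their delegated parts
\emph{omitted credits}.

\begin{claim}\label{cl: ideal}
The ideal supplements are valid, and each contains $O(1)$ orders. Together with the kept
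runs, they cost at most $Z$ plus a negligible amount.
\end{claim}

\begin{proof}
Call a request $(f,B)$ \emph{exceptional} if $f\notin B$ or the excess of $f$ is at least
$\theta_{b+1}/4$. In the first case there is an accident of depth $b$ at the left flank of $B$. In
the second there is one of depth $b+1$ at $P$, if $P$ is an atom, or at its right flank. An
accident accounts for at most three requests. A service has at most one other request,
since its excess and position determine $B$.

Consider a key service in $B$ with excess at least $\theta_b$. Its color is not reset. Its piece
ends in $B$, since otherwise the right flank gives an accident. The jump there is at least
the excess, so the color is open in $B$. Two facts follow. A kept key service belongs to a part
of its home or to the left flank of its home. Also, for a request by a key service, if the
color is free in a child to the left of $P$, then $B$ is the box of one of its spans and $P$ is
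delegated.

Thus every key count that a supplement or a declaration uses is supplied by its own order,
by a kept service, or by the number $s_c(J)$ of a rigid child. (The counts in a declaration
that come from beyond its cell are never kept services, because a free color that does not
fail is local at no part of a proper ancestor.)

Next consider a kept service that is not key and has a request that is not exceptional.
Its excess is below $\theta_{b+1}$, so its atom is a part of a cell of depth at most $b$. The atom
is therefore a part of $B$ or its left flank, and no order is created. Apart from exceptional
requests, then, each service is paid for at most once, by its kept runs or by one order. The
cells that create declarations of one color are disjoint and contain events, so there are at
most $q$ of them. The total cost exceeds that of $X$ by at most $6$ per accident and $q^2+q$ per
reset color. A declaration has credits in at most $q$ ancestors, so a supplement has $O(1)$
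orders.

It remains to check a declaration created in $J$, with event $r$. This is trivial for a failed
color. Otherwise all its queries are answered, and $c$ is local at no part of a proper ancestor
of $J$. The count $s'_P$ of a service that is not key is secured at the end of $J$, or its query
is spawned by the query from $r$ to the end of its piece, whose box is $B$. This settles reset
colors.

Suppose $c$ is not reset. We show that each key service $f$ beyond $J$ has a query $(r,u)$ with
$\bx(r,u)=\bx(r,f)$ and $u\ge r^-$, by induction from the last piece backwards. In the first
alternative of Claim~\ref{cl: locate}(b), use generation $0$. In the second, there is a query
$(r,u')$ with box $\bx(r,\hor(f))$ and $u'\ge r^+$, by induction or in generation $0$. Apply
part (a) to the child of this box that contains $f$. It shows that $(r,u')$ spawns
$(r,\alpha_c(s))$. This takes at most $q+1$ generations.

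Let a trimmed count from beyond $J$ be used in an ancestor $B$. If it is a mark, it is secured
at the end of $J$ or its query is spawned in generation $1$. Otherwise the next key service
exists and is not in the same child of $B$ as $f$. So $\bx(f,\hor(f))$ contains $B$ and equals
$\bx(r,\hor(f))$. By part (a), the trimmed count is again secured or its query is spawned. This
proves condition~2.

The terms in $B$ vanish unless $B$ has an event or a key service of $c$ to the right of $J_B$. In
that case $B$ is the box of a span, so it is funded, and it is the box of a query. A term $\low$
or $\up$ consists of fewer than $\theta_{b+1}/4$ ranks that are late at a cut atom, at most
$\gamma\theta_b$ trimmed ranks, and at most $q$ jumps smaller than $\theta_{b+1}$. This gives
condition~3. The last service has count $N_c(n)$, which gives condition~4.
\end{proof}

Let $\chi(B,P)$ be the sum of the ideal direct and declared charges on $P$, minus the omitted
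credits. Put $\Delta(B)=2\gamma'(q+1)\theta_{b(B)+1}n_B$ if $B$ is funded, and $\Delta(B)=0$ otherwise.
The budgets are
$$
\kappa(\text{root})=\tfrac12,\qquad \kappa(P)=\kappa(B)-\chi(B,P)-\Delta(B)\ \text{ for each child $P$ of $B$}.
$$
For a time $t$ of an atom $j$ that is a part of $B$, define $\chi_t(B,j)$ like $\chi(B,j)$, with one
change. A color with a kept run in $j$ that starts before $t$ contributes
$-(S_c(t)-\rho_c(j)-\theta_{b(B)})^+$. This bounds its account in any solution containing the kept
runs. The next claim is where the slack is spent.

\begin{claim}\label{cl: budget}
$d(t)-\sum_c\rho_c(j)+\chi_t(B,j)+\Delta(B)\le\kappa(B)$.
\end{claim}

\begin{proof}
Let $B_0\supseteq\dots\supseteq B_p=B$ be the cells containing $j$. Put $P_b=B_{b+1}$ for $b<p$, and
$P_p=j$. By~\eqref{eq: half}, it suffices to show that the charges on $P_0,\dots,P_p$, plus
$\sum_b\Delta(B_b)$, exceed $\sum_c(\rho_c(j)-S_c(t))$ by at most $\sigma_j/2$. By~\eqref{eq: funds},
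$\sum_b\Delta(B_b)\le\sigma_j/20$.

Call a cohort \emph{near} if, for some $b\le p$, it has an endpoint in $B_b$ and size
$h<G\theta_b$. Then $100h\lambda(B_b)\le1$, so it contributes at least $25h$ in
Lemma~\ref{lm: prices}(b). The near cohorts therefore have total size at most $\sigma_j/25$.

\emph{Positive terms.} For a child $P$ of a cell $B'$, each rank up to $\rho_c(P)$ in $I_c(P)$ lies
in $I_c(B')$. Indeed, $a_c(P)\ge a_c(B')$, and a key service after $P$ has trimmed count at least
$\rho_c(P)$. If $z_c(P)=\infty$ because $c$ is local at the right flank, then either $B'$ has the same
flank, or its last key count is at least $\rho_c(P)$. For reset colors, $z_c(B')$ is at least $\rho_c$
at the end of $B'$. Together with Claim~\ref{cl: locate}(c), this also shows that the ideal terms
$\low$ and $\up$ on $P_b$ count only ranks in $I_c(B_b)\setminus I_c(P_b)$. Hence no rank is charged
twice along the chain.

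Ranks in $(S_c(t),\rho_c(j)]$ are paid for. Set aside the ranks that are charged only because a
count was trimmed. Any other rank charged on $P_b$ falls under one of three cases.
\begin{enumerate}
\item Its event is in $P_b$. If it is counted by $\low$, the jump at that event is smaller than
$\theta_{b+1}$. If it is counted by $\up$, its cohort is late at the right flank of $P_b$, where $c$ is
not local. Either way the cohort is smaller than $\theta_{b+1}$.
\item Its event is to the left of $P_b$, and its service is in $P_b$ but is not before $P_b$. Then its
cohort is late at the left flank of $P_b$, and $c$ is not local there. So the cohort is smaller
than $\theta_{b+1}$.
\item Its event and its service are before $P_b$. The last key service before $P_b$ covers the rank,
so that service is not in $B_b$. The event is in $B_b$. By Claim~\ref{cl: locate}(c), the rank's
service is to the left of $B_b$. So its cohort is early at the left flank of $B_b$, and is smaller
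than $\theta_b$.
\end{enumerate}
For reset colors only the first case, with $\low$, occurs. For $b=p$ only the third case occurs: a
color that is open in $B$, and is both late and local at $j$, has a key local service, so its runs
are kept. In all cases the cohort is near, so these ranks number at most $\sigma_j/25$.

\emph{Negative terms.} We first ignore the rounding of counts. A color that is local at $j$ loses
at most $\theta_p$ against $(S_c(t)-\rho_c(j))^+$, whether or not its runs are kept. As
$\lambda_j\ge1/\sigma_j$, \eqref{eq: length} gives $\theta_p\le\delta\sigma_j$. So these colors lose at most
$\sigma_j/100$ in total.

Let another color have $y\ge1$ early ranks at $j$. Take the largest $b\le p$ with $G\theta_b\le y$; it
exists because $n$ is large. If $b=p$, the terms on $j$ give $y-\theta_b$. Otherwise let $y'$ count the
early ranks whose cohorts have no endpoint in $B_{b+1}$. The remaining $y-y'$ lie in near cohorts.
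The $y'$ ranks are served before $B_{b+1}$ and their event is after it, so the terms on
$P_b,\dots,P_p$ add up to at least $y'-\theta_b$. As $\theta_b\le y/G$, the total loss is at most
$\sigma_j/25+C_0'\sigma_j/G\le\sigma_j/10$.

\emph{Rounding.} Trimming a key service $f$ can raise a charge in $B_b$ only if
$B_b\subseteq\bx(f,\hor(f))$. The latter cell is funded and is the box of a span of the color. If its
depth is $b'$, we lose at most $\gamma\theta_{b'}$ in the positive terms, and the same in the one
request of $f$. A color has at most $2(q+1)$ key services. Rounding any other count $s'_P$ loses at
most $\gamma\theta_b$, in a funded cell that is the box of a span of the color. By~\eqref{eq: funds},
the total is at most $5(q+1)\gamma C_3\sigma_j\le\sigma_j/20$.

The losses add up to less than $\sigma_j/2$.
\end{proof}

\paragraph{The derivation.}
A cell of the last depth has no times and no open colors. It is a leaf that produces the empty
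solution. For any other cell $B$ we use the following nodes.

One leaf produces the kept runs of the atoms that are parts of $B$, and the ideal supplements of
the $O(1)$ colors that are local at these atoms. Every other color has a leaf that produces its
ideal supplement. The test at a leaf accepts only the leaf's object. A chain of nodes joins the
supplements of these other colors one at a time. Its tests require valid supplements whose direct
charges, on each part, sum to at most the ideal sum for the colors joined so far. Usages and
capacities at all these nodes are defined as for $B$, restricted to the colors with new
declarations; they are zero for the coordinates of $B$ itself.

The next node forms a tuple of the first leaf, the result of the chain, and solutions for the
children of $B$. It applies their tests, and it adds their usages and capacities.

The last node closes the coordinates of $B$ and carries the test for $B$. Its operation takes the
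union of the runs and orders, with the new and inherited declarations. If $B$ is funded, it also
performs a \emph{repair} in two cases: when $u_e>\bar u_e+\gamma'n_B$ for a coordinate $e$ of $B$, and
when at least $\gamma'n_B$ failed colors have queries with box $B$. The repair concerns each color that
is free in a child and has either a later event in $B$ or an answered query from that child with box
$B$. It adds the color's reference orders, and the order $(c,N_c(x))$ for the left end $x$ of every
part. It costs at most $(q+2\Theta+1)n_B$.

\begin{claim}\label{cl: correct}
These nodes form a derivation with $W=(q+2\Theta+1)/\gamma'^2$ and $\sum_v\pi_v\le\eps Z$.
\end{claim}

\begin{proof}
We check that the last operation turns any accepted tuple into an accepted solution. The runs are
compatible, and guaranteed counts are secured. Inherited declarations remain valid: if the query
backing a count lies in $B$, that count is now secured at the right end of $B$.

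Suppose there is no repair. Sum~\eqref{eq: step} over the colors. The direct charges total at most
their ideal sum. The declared charges exceed theirs by at most $\Delta(B)/2$. A failed color causes a
further discrepancy of at most $\theta_{b+1}$, either through an omitted credit, or through a declared
credit on an atom where its kept runs have started. This can happen only if $B$ is funded and the
color has a query with box $B$, so it adds at most $\Delta(B)/2$. Local colors that do not fail have
no declared charges. Hence $\sum_c(\acc_c^B-\acc_c^P)$ is at most $\chi(B,P)+\Delta(B)$ on a child, and
at most $\chi_t(B,P)+\Delta(B)$ on an atom.

Suppose there is a repair. A repaired color has no positive terms, and it secures the largest
possible $\cre$ and $\tp$. So its contribution is at most its direct charge, plus its ideal declared
charge, minus its omitted credit. Other colors have no declared charges or omitted credits. The same
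bounds follow.

In both cases~\eqref{eq: test} holds on a child by the definition of $\kappa$, and on an atom by
Claim~\ref{cl: budget}.

Declarations that are not inherited stop at $B$, so usages add. A color with a new declaration is free
in no child, so the capacities satisfy the first condition of a derivation. The quadratic term pays for a
repair of the first kind. We let $\pi_v$ pay for a repair of the second kind, and
use~\eqref{eq: failed}.
\end{proof}

\begin{claim}\label{cl: advice}
All tests and operations of the derivation can be computed in polynomial time with $O(\log n)$ bits of
advice.
\end{claim}

\begin{proof}
Consider the test for $J$. We write out its ends, its depth, $\theta_0$, its initial counts, and $\kappa(J)$.
The budget is a polynomially bounded multiple of $\gamma'\theta_0$. For each ancestor, we use $O(1)$ bits to
give its number of parts, the part containing $J$, and whether it is funded. Lemma~\ref{lm: table} gives
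the answered queries that cross the right end of $J$. These data determine the validity and the charges of
a declaration. It remains to describe the rigid colors and their numbers.

A rigid color has an event $r$ in $J$, and it is local at a part of a proper ancestor. As it does not fail,
$r$ is among the first or last $C_5\log n+1$ events of $J$. A bit vector of length $O(\log n)$ thus identifies
the rigid colors. For the $O(1)$ colors that are local at the right flank we write $s_c(J)$ in full. If
$s_c(J)$ is a mark, as it is for reset colors, $O(1)$ bits suffice.

For any other rigid color, let $f$ be its last key service in $J$. Its horizon lies beyond $J$. Let $\nu_c$ be
the number of cells among $J$ and its ancestors at whose right flanks $c$ is local. Then
$\sum_c\nu_c=O(\log n)$. Let $b'$ be the depth of $\bx(r,\hor(f))$. Claim~\ref{cl: locate}(a) applies to $J$, and
hence to a cell containing $J$ of depth at most $b'+1+\nu_c$. So $s_c(J)$ is a multiple of $\gamma\theta_{b'}$ within
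$\theta_{b'+1+\nu_c}$ of a mark. Given $b'$, it takes $O(1+\nu_c)$ bits.

To find $b'$, note that $\hor(f)$ is an event or the position of a key service $f'$ in a later piece. By
Claim~\ref{cl: locate}(b), $b'$ is the depth of $\bx(r,u)$, where $u$ is an event of $c$ or $u=\alpha_c(s)$ for the
count $s$ of $f'$. In the latter case part (a) applies to $\bx(r,f')$. As before, $s$ takes $O(1+\nu_c)$ bits, given
the depth of $\bx(r,\hor(f'))$. This recursion has at most $q+1$ stages.

We decode the stages backwards, for all rigid colors together. In a stage we need the depths of $\bx(r,u)$ for
$O(\log n)$ known times $u$ beyond $J$. These depths do not depend on $r\in J$, and they are monotone in $u$. So
they take $O(\log n)$ bits in total.

The other tests and operations for $B$ need the descriptions of $B$ and its children, the kept runs and
services, and $O(1)$ further numbers. An ideal supplement has $O(1)$ orders, and the entries of its
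declaration change $O(1)$ times, so it can be written out.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
Consider the reference of Lemma~\ref{lm: slack}. By Claims~\ref{cl: correct} and~\ref{cl: advice},
Lemma~\ref{lm: pool} applies to the derivation above. The sizes of the coordinates sum to at most
$(2\Theta+1)\sum_Bn_B=O(Z)$. Let $\zeta$ be a constant power of two with $60W\zeta\sum_en_e\le\eps Z$. By
Claim~\ref{cl: ideal}, the pool contains a solution accepted at the root whose cost is $Z$ plus a negligible
amount.

At the root every color that has items is free, with $a_c=0$ and $z_c\ge N_c(n)$. Hence
$\acc_c(t)\ge\rho_c(t-1)-\hat S_c(t)$, and~\eqref{eq: test} gives $\sum_c\hat S_c(t)\ge d(t)-\frac12$. Since counts
are integers, the schedule is feasible. Proposition~\ref{pr: model} gives an output sequence with at most
$(1+a\eps)Z$ blocks, for an absolute constant $a$. As $Z\ge2$, it has at most $(1+2a\eps)(Z-1)$ color changes.
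Rescaling $\eps$ completes the proof.
\end{proof}

\section{Concluding Remarks}

The exponent of our running time grows quickly with $1/\eps$, and the scheme is not practical. We do not know
whether a running time of $f(\eps)\cdot n^{c}$ with an absolute constant $c$ is possible. Our algorithm does not
round the relaxation of~\cite{AR13}, so it gives no new bound on the integrality gap. Finally, the analysis
pays for its exceptions with a small number of extra services of arbitrary colors. It therefore does not extend
as it stands to arbitrary color-dependent costs.

\end{document}
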